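\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\def\ZZ{{\mathbf Z}}
\def\QQ{{\mathbf Q}}
\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}
\def\fra{\mathfrak{a}}
\def\frb{\mathfrak{b}}
\def\frm{\mathfrak{m}}
\def\frn{\mathfrak{n}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\fpt}{fpt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\begin{document}

\title[ACC for $F$-pure thresholds]{The ascending chain condition for $F$-pure thresholds in fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $F$-pure thresholds of all ideals in all normal $F$-pure local rings of given dimension and characteristic satisfy the ascending chain condition, and that all their limits are rational. No $\QQ$-Gorenstein hypothesis and no bound on the embedding dimension are needed. The main ingredient is a compactness theorem: after collapsing what Frobenius splittings do not detect, a limit of such singularities is Noetherian.
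\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be an $F$-finite, normal, $F$-pure local ring of characteristic $p>0$. To every proper ideal $\fra$ of $R$, Takagi and Watanabe \cite{TW} attached the \emph{$F$-pure threshold} $\fpt(\fra)$, which plays in this setting the role of the log canonical threshold. A basic question about both invariants is how closely they can approach a given number $\lambda$ from below. In characteristic zero, Shokurov conjectured that the log canonical thresholds in a fixed dimension satisfy the \emph{ascending chain condition} (ACC): they contain no infinite strictly increasing sequence. This was proved for smooth varieties by de Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM}, and in general by Hacon, M\textsuperscript{c}Kernan and Xu \cite{HMX}.

In positive characteristic, Blickle, Musta\c{t}\u{a} and Smith \cite{BMS} showed that limits of $F$-pure thresholds of hypersurfaces in regular rings of fixed dimension are rational, and conjectured that these thresholds satisfy ACC. Musta\c{t}\u{a} and Zhang \cite[Theorem~3.3]{MZ} obtained a gap of size $p^{-N}$ below every rational $\lambda$ for hypersurfaces in a smooth family, with $N$ depending on the degrees of the equations. The conjecture for regular rings was proved by Sato \cite{Sato1}. In \cite{Sato2} he extended this to sharply $F$-pure pairs $(R,\Delta)$ for which the \emph{embedding dimension} of $R$ is bounded and $(p^e-1)(K_R+\Delta)$ is Cartier for a fixed $e$. As far as we know, the analogue of Shokurov's conjecture, in which only the dimension is fixed, has remained open, even for Gorenstein rings. Our goal is to prove it.

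We allow boundaries with hyperstandard coefficients in the sense of \cite{PS}. Given a power $Q>1$ of $p$, put
$$\Phi_Q=\left\{1-\frac{r}{n}\ \Big|\ n\in\ZZ_{>0},\ r\in[0,1],\ (Q-1)r\in\ZZ\right\}.$$
This set contains $0$, $1$, and all $1-\frac1n$. Every finite set of rational numbers in $[0,1]$ with denominators prime to $p$ lies in some $\Phi_Q$. Let $\cT(d,Q)$ be the set of all $\fpt(R,\Delta;\fra)$, where $R$ is an $F$-finite normal local domain of characteristic $p$ and dimension $\leq d$, the pair $(R,\Delta)$ is sharply $F$-pure with coefficients in $\Phi_Q$, and $\fra$ is a proper ideal. The following is our main result (see Corollary~\ref{cor_main} below).

\medskip
\noindent{\bf Theorem A}. For all $d$ and $Q$, the following hold:
\begin{enumerate}
\item[(i)] The set $\cT(d,Q)$ satisfies ACC. Equivalently, for every $\lambda>0$ there is $N=N(d,Q,\lambda)$ such that $\lambda-\mu\geq p^{-N}$ for every $\mu\in\cT(d,Q)$ with $\mu<\lambda$.
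\item[(ii)] Every number in the closure of $\cT(d,Q)$ is rational.
\end{enumerate}
\medskip

We do not assume that $K_R+\Delta$ is $\QQ$-Cartier, and the residue fields are arbitrary. In this generality the $F$-jumping numbers can be irrational \cite{Ajit}, so (ii) is not formal even for a single ring. On the other hand, we do not treat arbitrary sets of coefficients satisfying the descending chain condition, and our $N$ is not effective.

Following \cite{BMS}, \cite{dFEM} and \cite{Sato2}, we take a limit of a sequence of singularities. The difficulty is that when the embedding dimensions are unbounded, an ultraproduct of local rings is not Noetherian even after completion. We complete instead with respect to the ideals that govern Frobenius splittings. To explain this, let $(A,\frm)$ be a local ring with perfect residue field, not necessarily Noetherian, and let $\phi\colon A\to A$ be a surjective additive map with $\phi(a^Qb)=a\phi(b)$. Put
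$$I_e=\{a\in A\mid \phi^e(aA)\subseteq\frm\}.$$
A bound on the dimension leaves one trace that survives in the limit: a bound on the lengths of the rings $A/I_e$. It turns out that this is enough (see Theorem~\ref{thm_noeth} below).

\medskip
\noindent{\bf Theorem B}. If $A/I_e$ has length at most $Q^{ed}$ for every $e$, then $\varprojlim A/I_e$ is a Noetherian, strongly $F$-regular, complete local domain.
\medskip

The earlier work closest to Theorem~B that we know is that of Datta, Schwede and Tucker \cite{DST}. They conjectured that split-$F$-regular subalgebras of function fields are Noetherian, and proved this for monoid algebras by Diophantine approximation. Our limit rings need not lie in a function field, and our argument rests on the vanishing of a block Hankel determinant. Once the limit is known to be Noetherian, its threshold is rational by a theorem of Schwede and Tucker \cite{ST}. We then show that a lower bound for this threshold is certified by a single inclusion of ideals of finite colength, which passes back to the original rings.

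In \S 2 we review $F$-pure thresholds and replace pairs by rings with one map $\phi$. In \S 3 we give estimates for thresholds that do not involve the number of generators of the ideal. We prove Theorem~B in \S 4 and Theorem~A in \S 5. We end with some examples.

\section{Review of $F$-pure thresholds}

Throughout, $p$ is a prime and $Q>1$ is a fixed power of $p$. For a power $q$ of $p$, an additive map $\psi$ of modules is \emph{$q^{-1}$-linear} if $\psi(a^qx)=a\psi(x)$. We write $\ell(M)$ for the length of $M$, and $\frb^{[q]}=(b^q\mid b\in\frb)$.

\subsection{Thresholds of pairs}
Let $(R,\frm)$ be an $F$-finite normal local domain, $\Delta$ an effective $\QQ$-divisor, and $\fra\subseteq\frm$ an ideal. The triple $(R,\Delta,\fra^t)$ is \emph{sharply $F$-pure} if for some power $q>1$ of $p$ there is a $q^{-1}$-linear map $R(\lceil(q-1)\Delta\rceil)\to R$ taking an element of $\fra^{\lceil t(q-1)\rceil}$ to $1$. When this holds for $t=0$, the pair $(R,\Delta)$ is sharply $F$-pure, and $\fpt(R,\Delta;\fra)$ is the supremum of the $t$ for which it holds.

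For $q=Q^e$, let $I_e(R,\Delta)$ be the ideal of those $x\in R$ that are mapped into $\frm$ by every $q^{-1}$-linear map $R(\lceil(q-1)\Delta\rceil)\to R$ (cf.\ \cite{AE}). By composing maps, one sees that if the condition in the definition holds for $q$, then it holds for all powers of $q$. It follows that
\begin{equation}\label{eq_fpt}
\fpt(R,\Delta;\fra)=\limsup_{e\to\infty}\frac{\max\{N\mid\fra^N\not\subseteq I_e(R,\Delta)\}}{Q^e}.
\end{equation}

We will use the following two results. The first combines the correspondence between maps and divisors in \cite{Schwede} with \cite[Theorem~B]{ST}, which says that the $F$-jumping numbers of an ideal on an $F$-finite normal pair with $K+\Delta$ $\QQ$-Cartier form a discrete set of rational numbers.

\begin{theorem}\label{thm_ST}
Let $B$ be an $F$-finite Noetherian local domain and $\phi\colon B\to B$ a $Q^{-1}$-linear map. Suppose that for every nonzero $c\in B$ there is $e$ with $\phi^e(cB)=B$. Then $B$ is normal, and there is a strongly $F$-regular pair $(B,\Delta_\phi)$ with $(Q-1)(K_B+\Delta_\phi)\sim 0$ such that the $Q^{-e}$-linear maps $B((Q^e-1)\Delta_\phi)\to B$ are the maps $x\mapsto\phi^e(bx)$, with $b\in B$. For every nonzero proper ideal $\fra$, the number $\fpt(B,\Delta_\phi;\fra)$ is the first $F$-jumping number of $\fra$, and it is rational.
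\end{theorem}

The second is Chevalley's lemma: if $J_1\supseteq J_2\supseteq\cdots$ are ideals in a complete Noetherian local ring $(B,\frn)$, then for every $N$ there is $e$ such that $J_e\subseteq\frn^N+\bigcap_iJ_i$.

\subsection{Cartier rings}

\begin{definition}
A \emph{Cartier ring} is a local ring $(A,\frm,k)$ of characteristic $p$, not necessarily Noetherian, with $k$ perfect, together with a surjective $Q^{-1}$-linear map $\phi\colon A\to A$. For an ideal $\frb$ and $e\geq0$ we put
$$I_e(\frb)=\{x\in A\mid\phi^e(xA)\subseteq\frb\},\qquad I_e=I_e(\frm),\qquad \ell_e=\ell(A/I_e).$$
We say that $A$ has \emph{growth at most $d$} if $\ell_e\leq Q^{ed}$ for all $e$. A proper ideal is \emph{open} if it contains some $I_e$.
\end{definition}

It is clear from the definition that $I_n(I_e(\frb))=I_{n+e}(\frb)$ and $\frb^{[Q^e]}\subseteq I_e(\frb)$. If $y\notin I_e$, then $\phi^e(yb)=1$ for some $b$, hence $\phi^e(c^{Q^e}yb)=c$ for every $c$. Therefore
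\begin{equation}\label{eq_compose}
c\notin\frb\ \text{ and }\ y\notin I_e\quad\Longrightarrow\quad c^{Q^e}y\notin I_e(\frb).
\end{equation}
Since $\phi$ is surjective, we may take $y=1$. In particular, $c\notin I_e$ implies $c^Q\notin I_{e+1}$, and so $I_{e+1}\subseteq I_e$.

Let $q=Q^e$ and let $\frm$ act on $A/I_e$ through $q$-th powers. This action is zero, so $A/I_e$ becomes a $k$-vector space. Its dimension is $\ell_e$, since $k$ is perfect, and $(u,v)\mapsto\phi^e(uv)\bmod\frm$ is a nondegenerate bilinear form on it. Suppose that $\ell_e$ is finite. By lifting dual bases and inverting a matrix, we obtain elements $v_s,v'_s\in A$, for $1\leq s\leq\ell_e$, such that
\begin{equation}\label{eq_dual}
\phi^e(v_sv'_t)=\delta_{st}.
\end{equation}

For an open ideal $\frb$ and an ideal $\fra\subseteq\frm$ in a Cartier ring of finite growth, we put
$$\nu_n^{\frb}(\fra)=\max\{N\mid\fra^N\not\subseteq I_n(\frb)\}.$$
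This is finite since $A/I_n(\frb)$ is Artinian. By (\ref{eq_compose}), the sequence $\nu^{\frb}_n(\fra)/Q^n$ is nondecreasing. We denote its limit by $c^{\frb}(\fra)$, and write $c(\fra)=c^{\frm}(\fra)$. These numbers are versions of the $F$-thresholds of \cite{MTW}, known as Cartier thresholds (see \cite{BC}).

\subsection{From pairs to Cartier rings}
The following construction uses the anticanonical algebra of a pair (cf.\ \cite{CEMS}). We do not need this algebra to be Noetherian.

\begin{proposition}\label{prop_pair}
For every $t\in\cT(d,Q)$, there is a Cartier ring $A$ of growth at most $d+1$ and a proper ideal $\fra$ of $A$ with $c(\fra)=t$.
\end{proposition}

\begin{proof}
Write $t=\fpt(R,\Delta;\fra)$. Since $F$-finite rings are excellent \cite{Kunz}, we may complete $R$ without changing $t$, the coefficients of $\Delta$, or normality. We may thus assume that $R$ contains its residue field $k$. Let $L$ be the fraction field of $R$, choose a canonical divisor $K$, and let $\Tr\colon L\to L$ be the corresponding $Q^{-1}$-linear trace map. Duality for Frobenius gives, for every Weil divisor $G$ and every $q=Q^e$:
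\begin{enumerate}
\item[(a)] $\Tr(R(K+QG))\subseteq R(K+G)$.
\item[(b)] The $q^{-1}$-linear maps $R(G)\to R$ are the maps $x\mapsto\Tr^e(hx)$, with $h\in R((1-q)K-G)$.
\end{enumerate}

Consider the graded subring $S=\bigoplus_{j\geq0}S_jT^j$ of $L[T]$, where
$$S_j=R\big(-j(Q-1)K-\lceil j(Q-1)\Delta\rceil\big).$$
We claim that $\Tr(S_{Qj+1})\subseteq S_j$. Put $J=j(Q-1)$. By (a), applied to $G=-(J+1)K-\lceil J\Delta\rceil$, it is enough to show that
$$\lceil(QJ+Q-1)b\rceil\geq Q\lceil Jb\rceil\quad\text{for all } b=1-\tfrac rn\in\Phi_Q.$$
Let $m=\lfloor Jr/n\rfloor$. Since $Jr$ is an integer, we have $Jr\leq nm+n-1$, and therefore $(QJ+Q-1)r\leq Qn(m+1)-1$. Hence $\lfloor(QJ+Q-1)r/n\rfloor\leq Qm+Q-1$, which is the required inequality.

We define $\phi(hT^{Qj+1})=\Tr(h)T^j$, and let $\phi$ be zero in the other degrees. This is a $Q^{-1}$-linear map, and it extends to the localization $A$ of $S$ at $\frm_R+S_{>0}$. The map $\phi^e$ takes $S_{(q-1)/(Q-1)}$ to $S_0=R$ by $\Tr^e$, and takes the other graded pieces into $S_{>0}$. By (b), we have $I_e\cap R=I_e(R,\Delta)$. Since the pair is sharply $F$-pure, some $\phi^e$ with $e\geq1$ is surjective, hence so is $\phi$. Moreover, $\fra^N\subseteq I_e(R,\Delta)$ if and only if $(\fra A)^N\subseteq I_e$.

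We next bound $\ell_e$. Suppose that $u_1,\ldots,u_m\in A$ are linearly independent in $A/I_e$, with $k$ acting through $q$-th powers. There are $u'_1,\ldots,u'_m$ such that the matrix $(\phi^e(u_su'_t))$ is invertible, hence the $u_s$ are linearly independent over $L(T)^q$. By \cite{Kunz}, we have $[L:L^q]=q^{\dim R}[k:k^q]$. Therefore
$$\ell_e\cdot[k:k^q]\leq[L(T):L(T)^q]\leq q^{d+1}[k:k^q].$$
If $k$ is perfect, we are done by (\ref{eq_fpt}).

In general, let $k'$ be the perfect closure of $k$, and let $A'=A\otimes_kk'$, a local ring with residue field $k'$. Choose a $p$-basis $\lambda_1,\ldots,\lambda_a$ of $k$ and put
$$\phi'(x\otimes\mu)=\sum_{\alpha\in(\ZZ/Q\ZZ)^a}\phi(x\lambda^{-\alpha})\otimes(\lambda^\alpha\mu)^{1/Q}.$$
Each term is independent of the representative of $\alpha$. The formula is compatible with moving an element of $k^Q$, or one of the $\lambda_i$, across the tensor product, so it defines a $Q^{-1}$-linear map on $A'$. The iterate $\phi'^e$ is given by the same formula, with $\phi^e$ and $q$ in place of $\phi$ and $Q$. Hence the $q$-th power of the residue of $\phi'^e(x\otimes\mu)$ is $\beta(x)\mu$, where
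$$\beta(x)=\sum_\alpha\big(\phi^e(x\lambda^{-\alpha})\bmod\frm\big)^q\lambda^\alpha$$
is a $k$-linear functional on $A$. The $\lambda^\alpha$ are independent over $k^q$, so $I_e$ is the kernel of the bilinear form $\beta(xy)$. This kernel commutes with field extension, hence $I_e(A')=I_e\otimes_kk'$. Thus $(A',\phi')$ is a Cartier ring with the same numbers $\ell_e$, and $c(\fra A')=t$.
\end{proof}

\section{Estimates for thresholds}

In this section $A$ is a Cartier ring of growth at most $d$. All ideals denoted by $\frb$ are open, and all ideals denoted by $\fra$ are proper. We begin with some formal properties.

\begin{lemma}\label{lem_formal}
The following hold:
\begin{enumerate}
\item[(i)] $c^{\frb}(\fra)$ is the supremum of $c^{\frb}(\fra')$ over the finitely generated $\fra'\subseteq\fra$.
\item[(ii)] $c^{\frb}(\fra+\fra')\leq c^{\frb}(\fra)+c^{\frb}(\fra')$.
\item[(iii)] If $c^{\frb}(\fra)<1$, then $\fra\subseteq\frb$.
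\item[(iv)] $c^{\frb\cap\frb'}(\fra)=\max\{c^{\frb}(\fra),c^{\frb'}(\fra)\}$. In particular, $\frb\subseteq\frb'$ implies $c^{\frb}(\fra)\geq c^{\frb'}(\fra)$.
\item[(v)] $c^{I_e}(\fra)=Q^ec(\fra)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $c^{\frb}(\fra)=\sup_n\nu_n^{\frb}(\fra)/Q^n$. This gives (iii), by taking $n=0$, and also (i), since each $\nu^{\frb}_n(\fra)$ is attained by a finitely generated subideal. Part (ii) follows from $(\fra+\fra')^{M+N+1}\subseteq\fra^{M+1}+\fra'^{N+1}$. The last two parts follow from $I_n(\frb\cap\frb')=I_n(\frb)\cap I_n(\frb')$ and $I_n(I_e)=I_{n+e}$.
\end{proof}

The next result is a form of Skoda's theorem in which the growth of $A$ replaces the number of generators of $\fra$.

\begin{proposition}\label{prop_skoda}
With the above notation, the following hold:
\begin{enumerate}
\item[(i)] $\nu_0^{\frb}(\fra)\leq c^{\frb}(\fra)\leq\nu_0^{\frb}(\fra)+d+1$.
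\item[(ii)] If $N\geq0$ is an integer and $c^{\frb}(\fra)>N+d+1$, then $\frb'=(\frb:\fra^N)$ is open and $c^{\frb'}(\fra)=c^{\frb}(\fra)-N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $I_e\subseteq\frb$, and let $q=Q^n$ with $n>ed$. The ring $B=A/I_n(\frb)$ has length at most $Q^{ed}q^d<q^{d+1}$. Put $\nu=\nu_n^{\frb}(\fra)$ and choose $x_1,\ldots,x_r\in\fra$ that generate $\fra B$.

Order the monomials in the $x_i$ first by degree and then lexicographically. Call a monomial \emph{standard} if it does not lie in the ideal of $B$ generated by the larger monomials. There are at most $\ell(B)$ standard monomials, and every divisor of a standard monomial is standard. The largest monomial $x^\alpha$ that is nonzero in $B$ is standard and has degree $\nu$. Hence $\prod_i(\alpha_i+1)<q^{d+1}$.

Write $\alpha_i=q\beta_i+\rho_i$, with $0\leq\rho_i\leq q-1$. By concavity of the logarithm, we have $\alpha_i+1\geq\rho_i+1\geq q^{\rho_i/(q-1)}$. It follows that $\sum_i\rho_i<(d+1)(q-1)$, and therefore
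\begin{equation}\label{eq_beta}
|\beta|>\frac{\nu}{q}-(d+1).
\end{equation}
Since $x^\alpha\notin I_n(\frb)$ and $\frb^{[q]}\subseteq I_n(\frb)$, we have $x^\beta\notin\frb$, hence $|\beta|\leq\nu_0^{\frb}(\fra)$. Letting $n$ go to infinity in (\ref{eq_beta}) gives the second inequality in (i). The first is clear.

In the setting of (ii), part (i) shows that $\fra^N\not\subseteq\frb$, so $\frb'$ is open. Directly from the definition,
$$I_n(\frb')=\big(I_n(\frb):(\fra^N)^{[q]}\big).$$
This gives $\nu_n^{\frb'}(\fra)\leq\nu-Nq$. For $n\gg0$, we have $|\beta|\geq N$ by (\ref{eq_beta}). Choose $\beta'\leq\beta$ with $|\beta'|=N$. Then $x^{\alpha-q\beta'}\notin I_n(\frb')$, hence $\nu_n^{\frb'}(\fra)=\nu-Nq$. This proves (ii).
\end{proof}

By applying (i) to $\frb=I_e$, we see that thresholds are approximated at a rate that only depends on $d$:
\begin{equation}\label{eq_uniform}
0\leq c(\fra)-\frac{\nu_e^{\frm}(\fra)}{Q^e}\leq\frac{d+1}{Q^e}.
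\end{equation}
In particular, $c(\fra)\leq d+1$.

\section{A finiteness theorem}

Our goal in this section is to prove the following result.

\begin{theorem}\label{thm_noeth}
If $A$ is a Cartier ring of growth at most $d$, then $\widehat A=\varprojlim A/I_e$ is an $F$-finite, Noetherian, complete local domain. The map $\phi$ extends to $\widehat A$, making it a Cartier ring with $\widehat A/I_e(\widehat A)=A/I_e$ for all $e$, and $(\widehat A,\phi)$ satisfies the hypothesis of Theorem~\ref{thm_ST}.
\end{theorem}

Since $\phi(I_{e+1})\subseteq I_e$, the ideal $\bigcap_eI_e$ is preserved by $\phi$. Dividing by it does not change the rings $A/I_e$, so we assume in this section that $\bigcap_eI_e=0$.

The first lemma says that the generic rank of the pairing $\phi^n(uu')$ is not much larger than its rank $\ell_n$ at the closed point.

\begin{lemma}\label{lem_rank}
There is $n\geq1$ such that $L:=(Q^n-1)\ell_n$ is at least $2$, and for all $u_1,\ldots,u_L,u_1',\ldots,u_L'\in A$ we have $\det\big(\phi^n(u_su'_t)\big)=0$.
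\end{lemma}

\begin{proof}
Consider first arbitrary $n$ and $L$, and elements $u_s,u'_t$ as in the statement. Let $c$ be the determinant and $q=Q^n$. If $\sum_sb_s^qu_s\in I_{n+e}$, then $\sum_sb_s\phi^n(u_su'_t)\in I_e$ for all $t$, hence $cb_s\in I_e$ for all $s$. Thus the kernel of the map
$$A^L\to A/I_{n+e},\qquad(b_s)\mapsto\sum_sb_s^qu_s,$$
is contained in $(I_e:c)^{\oplus L}$. This map is linear if $A$ acts on the target through $q$-th powers, which does not change lengths since $k$ is perfect. We obtain
\begin{equation}\label{eq_rank}
\ell_{n+e}\geq L\cdot\ell\big(A/(I_e:c)\big)=L\cdot\Big(\ell_e-\ell\big(A/(I_e+cA)\big)\Big).
\end{equation}
Applying this to the elements in (\ref{eq_dual}) gives $\ell_{n+e}\geq\ell_n\ell_e$. Therefore the limit $\gamma=\lim_e\ell_e^{1/e}$ exists, and $1\leq\gamma\leq Q^d$.

Since $((Q^n-1)\ell_n)^{1/n}$ converges to $Q\gamma$, we can choose $n$ such that $L=(Q^n-1)\ell_n>2\gamma^n$. Suppose that for this choice some determinant $c$ is nonzero, and choose $h$ with $c\notin I_h$. For $0\leq j<Q^e$, it follows from (\ref{eq_compose}) that $c^jy\in I_{e+h}$ implies $y\in I_e$. Consequently
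$$\big((c^{j+1}A+I_{e+h}):c^j\big)\subseteq cA+I_e.$$
The chain of ideals $c^jA+I_{e+h}$ thus has $Q^e$ successive quotients that surject onto $A/(I_e+cA)$, so that
$$\ell\big(A/(I_e+cA)\big)\leq\ell_{e+h}/Q^e.$$
The $e$-th root of $\ell_{e+h}/(Q^e\ell_e)$ converges to $1/Q$, hence the right-hand side is at most $\ell_e/2$ for $e\gg0$. By (\ref{eq_rank}), we get $\ell_{n+e}\geq\frac L2\ell_e$ for all $e\gg0$. This implies $\gamma^n\geq L/2$, a contradiction.
\end{proof}

We fix $n$ and $L$ as in the lemma, and put $q=Q^n$ and $\kappa=L/(L-1)>1$. The key point is that $I_{n+e}$ is integral over a fixed fractional power of $I_e$ with exponent larger than $1$.

\begin{lemma}\label{lem_hankel}
For every $e\geq0$ and every $x\in I_{n+e}$, we have
\begin{equation}\label{eq_hankel}
x^L\in\sum_{m=2}^Lx^{L-m+1}(I_e)^m.
\end{equation}
Consequently, $c^{\frb}(I_{n+e})\leq\kappa^{-1}c^{\frb}(I_e)$ for every open ideal $\frb$.
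\end{lemma}

\begin{proof}
Choose $v_s,v'_s$, for $1\leq s\leq\ell_n$, with $\phi^n(v_sv'_t)=\delta_{st}$. Consider the $L\times L$ matrix whose rows and columns are indexed by pairs $(i,s)$ and $(j,t)$, with $1\leq i,j\leq q-1$, and whose entries are
$$\phi^n\big(x^iv_s\cdot x^jv'_t\big).$$
Its determinant is zero by Lemma~\ref{lem_rank}. The entry lies in $I_e$ if $i+j<q$, and it is equal to $x\delta_{st}$ if $i+j=q$. If $i+j>q$, it is equal to $x\phi^n(x^{i+j-q}v_sv'_t)$, hence it lies in $xI_e$.

In the expansion of the determinant, the terms that only involve entries with $i+j=q$ add up to $\pm x^L$. Consider any other term, and suppose that it involves $m\geq1$ entries with $i+j\neq q$. The sum of $i+j-q$ over the $L$ entries of a term is zero. Therefore the term has at least one entry with $i+j>q$ and at least one with $i+j<q$. It follows that $m\geq2$ and that the term lies in $x^{L-m+1}(I_e)^m$. This proves (\ref{eq_hankel}).

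We make the convention that a power of an ideal with exponent $\leq0$ is $A$. Since $m\geq\kappa(m-1)$ for $m\leq L$, it follows from (\ref{eq_hankel}), by induction on $N$, that
$$x^N\in(I_e)^{\lceil\kappa(N-L)\rceil}\quad\text{for all }N\geq0.$$
If $\fra\subseteq I_{n+e}$ is generated by $r$ elements, we deduce that $\fra^N\subseteq(I_e)^{\lceil\kappa(N-rL)\rceil}$. Hence $\kappa(\nu_j^{\frb}(\fra)-rL)\leq\nu_j^{\frb}(I_e)$ for all $j$, and so $\kappa\,c^{\frb}(\fra)\leq c^{\frb}(I_e)$. We conclude by Lemma~\ref{lem_formal}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_noeth}]
Let $J\subseteq\frm$ be a finitely generated ideal with $\frm=J+I_n$. Given any $e$, put $\frb=J+I_e$. Proposition~\ref{prop_skoda}(i) shows that $c^{\frb}(\frm)$ is finite and that $c^{\frb}(J)\leq d+1$. By Lemmas~\ref{lem_formal}(ii) and \ref{lem_hankel}, and since $I_0=\frm$, we have
$$c^{\frb}(\frm)\leq c^{\frb}(J)+c^{\frb}(I_n)\leq d+1+\kappa^{-1}c^{\frb}(\frm).$$
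Therefore $c^{\frb}(\frm)\leq L(d+1)$, a bound that is independent of $e$.

Choose $j$ with $\kappa^j>L(d+1)$. Applying Lemma~\ref{lem_hankel} $j$ times gives $c^{\frb}(I_{jn})<1$. By Lemma~\ref{lem_formal}(iii), we conclude that
$$I_{jn}\subseteq J+I_e\quad\text{for every }e.$$
Let $y_1,\ldots,y_r\in\frm$ consist of generators of $J$ and of elements that generate $\frm$ modulo $I_{jn}$. Then the $y_i$ generate $\frm/I_e$ for every $e$.

Since $k$ is perfect, each Artinian ring $A/I_e$ has a unique coefficient field. We thus get compatible surjections $P=k[[Y_1,\ldots,Y_r]]\to A/I_e$. By Chevalley's lemma, applied to their kernels, the induced map $P\to\widehat A$ is surjective. Hence $\widehat A$ is Noetherian, complete, local, and $F$-finite.

Since $\phi(I_{e+1})\subseteq I_e$, the map $\phi$ extends to a $Q^{-1}$-linear map on $\widehat A$, whose image contains $1$. The residue of $\phi^e(xy)$ only depends on the images of $x$ and $y$ in $A/I_e$, hence $I_e(\widehat A)$ is the kernel of $\widehat A\to A/I_e$. In particular, every nonzero $c\in\widehat A$ lies outside some $I_e(\widehat A)$, that is, $\phi^e(c\widehat A)=\widehat A$. Finally, (\ref{eq_compose}) shows that a product of nonzero elements of $\widehat A$ is nonzero.
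\end{proof}

\section{The ascending chain condition}

We now combine the results of the previous two sections.

\begin{theorem}\label{thm_limit}
For $i\geq1$, let $A_i$ be a Cartier ring of growth at most $d$, let $\fra_i$ be a proper ideal of $A_i$, and put $t_i=c(\fra_i)$. If the $t_i$ converge to $t$, then the following hold:
\begin{enumerate}
\item[(i)] The number $t$ is rational.
\item[(ii)] We have $t_i\geq t$ for infinitely many $i$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $t>0$. Fix a nonprincipal ultrafilter $\cU$ on the positive integers. We say that a property holds for \emph{almost all} $i$ if it holds on a member of $\cU$.

The ultraproduct $A$ of the $A_i$ is a local ring with perfect residue field, and the maps $\phi$ make it a Cartier ring. By {\L}o\'s's theorem, $A/I_e$ is the ultraproduct of the rings $A_i/I_e(A_i)$. These have length at most $Q^{ed}$, so $A$ has growth at most $d$. Let $\widehat A$ be as in Theorem~\ref{thm_noeth}, and let $\fra\subseteq\widehat A$ be the ideal generated by the ultraproduct of the $\fra_i$.

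For a fixed $E$, all ideals in the rings $A_i/I_E(A_i)$ are generated by at most $Q^{Ed}$ elements. Hence products, colon ideals and finite intersections in these rings commute with the ultraproduct. We obtain the following transfer principle: an inclusion between ideals built by these operations from $\fra$ and $I_0,\ldots,I_E$ holds in $\widehat A/I_E$ if and only if the corresponding inclusion holds in $A_i/I_E(A_i)$ for almost all $i$.

In particular, for every $e$ we have $\nu_e^{\frm}(\fra)=\nu_e^{\frm}(\fra_i)$ for almost all $i$. By (\ref{eq_uniform}), we get $c(\fra)=t$. Thus $\fra\neq0$, and it follows from (\ref{eq_fpt}) and Theorem~\ref{thm_ST} that $t=\fpt(\widehat A,\Delta_\phi;\fra)$ is rational. This proves (i).

Since $t$ is rational, there are a number $s>d+1$ and an infinite set $\Sigma$ of positive integers such that
$$N_e:=Q^et-s\in\ZZ_{\geq0}\quad\text{for all }e\in\Sigma.$$
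For $e\in\Sigma$, consider the ideal $\frb_e=(I_e:\fra^{N_e})$ of $\widehat A$. It contains $I_e$, hence it contains a power of the maximal ideal.

The ideals $\bigcap_{e\in\Sigma,\,e\geq j}\frb_e$ increase with $j$. Since $\widehat A$ is Noetherian, they stabilize, so there is $j\in\Sigma$ with $\bigcap_{e\in\Sigma,\,e>j}\frb_e\subseteq\frb_j$. By Chevalley's lemma, there is a finite nonempty set $\Sigma'\subseteq\Sigma$ of integers larger than $j$ such that
\begin{equation}\label{eq_certificate}
\bigcap_{e\in\Sigma'}\frb_e\subseteq\frb_j.
\end{equation}
All ideals in (\ref{eq_certificate}) contain $I_E$, where $E=\max\Sigma'$. By the transfer principle, for almost all $i$ the same inclusion holds for the ideals $\frb_{e,i}=(I_e(A_i):\fra_i^{N_e})$ of $A_i$.

Since $t_i\to t$ and $s>d+1$, we also have $Q^et_i>N_e+d+1$ for all $e\in\Sigma'\cup\{j\}$ and almost all $i$. For such $e$ and $i$, Lemma~\ref{lem_formal}(v) and Proposition~\ref{prop_skoda}(ii) give
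$$c^{\frb_{e,i}}(\fra_i)=Q^et_i-N_e=s+Q^e(t_i-t).$$
We now apply Lemma~\ref{lem_formal}(iv) to the inclusion (\ref{eq_certificate}) in $A_i$. For almost all $i$, we obtain
$$s+Q^j(t_i-t)\leq\max_{e\in\Sigma'}\big(s+Q^e(t_i-t)\big).$$
Every $e\in\Sigma'$ is larger than $j$, so this inequality forces $t_i\geq t$.
\end{proof}

\begin{corollary}\label{cor_main}
The set $\cT(d,Q)$ satisfies ACC, and its closure is contained in $\QQ$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop_pair}, all elements of $\cT(d,Q)$ are thresholds in Cartier rings of growth at most $d+1$. They are bounded above by $d+2$, by (\ref{eq_uniform}). A strictly increasing sequence would therefore converge, contradicting Theorem~\ref{thm_limit}(ii). The second assertion follows from Theorem~\ref{thm_limit}(i).
\end{proof}

We also obtain the constructibility of the $F$-pure threshold, with no hypothesis on the canonical divisor.

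\begin{corollary}
Let $X$ be a Noetherian, $F$-finite, normal, integral scheme, and let $\Delta$ be a divisor with coefficients in $\Phi_Q$ such that $(X,\Delta)$ is sharply $F$-pure at every point. For every coherent ideal $\fra$, the function $x\mapsto\fpt(\mathcal O_{X,x},\Delta;\fra)$ takes only finitely many values on $V(\fra)$, and its level sets are locally closed.
\end{corollary}

\begin{proof}
Sharp $F$-purity is an open condition, hence the set $Z_t\subseteq V(\fra)$ where the function is $\leq t$ is closed. If $t'<t$ and $t$ is a value of the function, then $Z_{t'}\subsetneq Z_t$. Since $X$ is Noetherian, the set of values has no infinite strictly decreasing sequence. Since $X$ has finite dimension \cite{Kunz}, it has no infinite strictly increasing sequence, by Corollary~\ref{cor_main}. It is therefore finite, and each level set is a difference of two of the $Z_t$.
\end{proof}

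\section{Examples}

We first note that both the dimension and the characteristic have to be fixed in Theorem~A.

\begin{example}
If $\frm$ is the maximal ideal of $k[[x_1,\ldots,x_n]]$, then $\fpt(\frm^{n+1})=n/(n+1)$, which increases with $n$. In dimension three, the $F$-pure threshold of $x^5+y^5+z^5$ is $\frac35-\frac1{5p}$ when $p>2$ and $p\equiv2\pmod5$, by \cite[Example~6.5]{MZ}. These numbers increase with $p$.
\end{example}

The last example illustrates Theorem~B for a sequence of Gorenstein singularities with unbounded embedding dimension. It shows that the limit can have smaller dimension and still be singular.

\begin{example}
Let $k$ be a perfect field and take $Q=p$. For $n\geq3$ prime to $p$, let $A_n\subseteq k[[x,y,z]]$ consist of the power series in the monomials $x^iy^jz^l$ with $i+j\equiv2l\pmod n$. This is the three-dimensional Gorenstein quotient singularity of type $\frac1n(1,1,-2)$. The monomials $x^iy^{n-i}$ are minimal generators of its maximal ideal, so its embedding dimension is larger than $n$.

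The standard trace map of $k[[x,y,z]]$ preserves $A_n$ and makes it a Cartier ring of growth at most $3$. For $q=p^e$, we have $I_e=A_n\cap(x^q,y^q,z^q)$, because every monomial of $A_n$ with exponents less than $q$ divides $(xyz)^{q-1}$ in $A_n$. If $n>2q$, then $A_n/I_e$ has a basis given by the monomials with $i,j,l<q$ and $i+j=2l$. The ring $\widehat A$ attached to an ultraproduct of the $A_n$ is therefore
$$K[[x^2z,\,xyz,\,y^2z]],$$
where $K$ is an ultrapower of $k$. This is the two-dimensional ordinary double point.
\end{example}

\end{document}
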